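\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\zo}{\{0,1\}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\unit}{\mathbf{e}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\guess}{\mathsf{guess}}
\newcommand{\res}{\mathsf{res}}

\title{Lower Bounds for Algebraic Labeling Schemes\\ and Two-Server Private Information Retrieval}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
If entire directions are deleted from a hypercube, a parity bit at each vertex tells which edges
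remain. We show that nothing similar is possible in graphs of polynomial degree: for every properly
edge-colored graph with $n^{1+\varepsilon}$ edges, labels that tell which colors remain must have size
$n^{\Omega(\varepsilon^2)}$, provided that either the encoder or the decoder is linear. This holds even
when counting gives only a constant lower bound. The same argument shows that two-server private
information retrieval from a database of size $d$, with linear answers or linear reconstruction,
requires $\Omega(\log^2 d/\log\log d)$ bits of communication. To our knowledge, this is the first
superlogarithmic lower bound for these schemes. It also shows that matching vector families in
$\bZ_6^r$ have size $2^{O(\sqrt{r\log r})}$. All of these results follow from an extension, from points
to subspaces, of the logarithmic bound on the degeneracy of subgraphs of hypercubes.
\end{abstract}

\section{Introduction}

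We give a lower-bound method for labeling schemes that is not a counting argument. It applies to
schemes with a linear encoder or a linear decoder, over any field. Its main consequence is a
superlogarithmic lower bound for linear two-server private information retrieval, a problem studied
since the work of Goldreich, Karloff, Schulman, \& Trevisan \cite{GKST06}.

\paragraph*{Adjacency labeling.}
An adjacency labeling scheme \cite{KNR92} gives each vertex of a graph a short label, so that two labels
determine whether their vertices are adjacent. The standard lower bound counts graphs: $r$ labels of
$s$ bits describe at most $2^{rs}$ induced subgraphs. Hatami \& Hatami \cite{HH22} used random graph
classes to show that this bound can be far from the truth, refuting the Implicit Graph Conjecture.
Subgraphs of hypercubes were a candidate for an explicit example of such a gap, until Esperet, Harms, \&
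Zamaraev \cite{EHZ23} showed that subgraphs of Cartesian products meet the counting bound whenever their
factors do. They pointed out that an explicit counterexample needs a lower-bound technique for labeling
schemes.

A central step in \cite{EHZ23} adds up the labels of the factors modulo $2$, so that all but one of them
cancel along an edge. Here is the simplest instance. Color each edge of the hypercube $\zo^d$ by its
direction, and keep color $j$ if and only if $z_j=1$. If $x$ is labeled with the bit
$\langle x,z\rangle \bmod 2$, then the labels on an edge of color $j$ add up to $z_j$. One bit per vertex
thus serves $d$ colors, but the graph has $2^d$ vertices. We ask whether short labels can do the same in
any graph with $d^{O(1)}$ vertices.

Formally, let $H$ be a multigraph whose edges have colors in $[d]$, and let $\bF$ be a field. A
\emph{color labeling scheme} of \emph{size} $s\ge1$ has an encoder $\ell_x$ for each vertex $x$, taking
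values in $\bF^s$, and a decoder $D_e$ for each edge $e$, such that
\begin{equation}\label{eq:scheme}
  D_e(\ell_x(z),\ell_y(z))=z_j \qquad\text{for every input $z$ and every edge $e=xy$ of color $j$.}
\end{equation}
The decoder knows $H$ and $e$ for free. We call the scheme \emph{algebraic} if it has one of the
following three forms.
\begin{enumerate}[label=(\Alph*),itemsep=0pt]
\item The inputs are $z\in\bF^d$, the encoders are linear, and the decoders are arbitrary.
\item The inputs are $z\in\zo^d$, the encoders are arbitrary, and each $D_e^{-1}(0)$ is an affine subspace
of $\bF^{2s}$. This includes all linear decoders.
\item The encoders and decoders are polynomial maps of any degree, and \eqref{eq:scheme} is an identity of
polynomials in $z$. Correctness on $\bF^d$ implies this if the product of the encoding and decoding
degrees is less than $|\bF|$.
\end{enumerate}

\paragraph*{Private information retrieval.}
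In two-server private information retrieval (PIR), introduced by Chor, Goldreich, Kushilevitz, \& Sudan
\cite{CGKS98}, two servers hold a database $z$ of length $d$. A client who wants $z_j$ draws a pair of
queries $(x,y)$ from a distribution $\mu_j$, sends one query to each server, and recovers $z_j$ from the
answers $\ell_x(z)$ and $\ell_y(z)$. Privacy means that neither marginal of $\mu_j$ depends on $j$. This
is a color labeling scheme: the vertices are the possible queries to the two servers, and the edges of
color $j$ are the pairs in the support of $\mu_j$.

Polynomial interpolation gives communication $O(d^{1/3})$ \cite{CGKS98,BIK05,WY07}, and Dvir \& Gopi
\cite{DG16} achieved $2^{O(\sqrt{\log d\log\log d})}$. These schemes have form (A), the latter in its
version over $\bF_3$. The best general lower bound we know is $(5-o(1))\log d$, due to Wehner \& de Wolf
\cite{WW05}, who improved the constants of \cite{Man98,KW04}. Stronger bounds are known when the answers
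are very short. With $s$-bit answers the queries need $d/2^{O(s)}$ bits \cite{GKST06,KW04,WW05}, which says
nothing once $s\ge\log d$. Dvir \& Shpilka \cite{DS07} treat linear answers consisting of one element of an
arbitrary field. Razborov \& Yekhanin \cite{RY07} prove an $\Omega(d^{1/3})$ bound for bilinear group-based
schemes, a model that does not contain the scheme of \cite{DG16}.

\paragraph*{Results and techniques.}
Our first result answers the question above for algebraic schemes, with no assumption on the structure
of the graph.

\begin{theorem}\label{thm:labels}
Fix $0<\varepsilon\le1$ and let $n$ be sufficiently large. Let $H$ be an $n$-vertex multigraph with at
least $n^{1+\varepsilon}$ edges, properly edge-colored with at most $n^2$ colors. Then every algebraic
color labeling scheme for $H$ has size at least $n^{\varepsilon^2/40}$.
\end{theorem}

\noindent
There are such graphs for which counting, applied to any induced subgraph, cannot prove a lower bound
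larger than $3$ (Proposition~\ref{prop:counting}). For private information retrieval we obtain a
tradeoff between queries and answers.

\begin{theorem}\label{thm:pir}
Every algebraic two-server PIR scheme for databases of length $d$, with queries of at most $q$ bits and
answers of $s$ field elements, satisfies
\[
  q+\log d=\Omega\left(\frac{\log^2 d}{\log (2s)}\right).
\]
In particular, its communication is $\Omega(\log^2 d/\log\log d)$, and queries of $O(\log d)$ bits require
$s=d^{\Omega(1)}$. Moreover, if $s$ is constant, then $q=\Omega(d^{1/s})$, whatever the size of the field.
\end{theorem}

\noindent
For schemes of form (A), the theorem also allows the client to err with constant probability. The
corresponding statement for codes is that two-query linear locally decodable codes have superpolynomial
length as long as their symbols consist of $d^{o(1)}$ field elements.

\begin{corollary}\label{cor:ldc}
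Fix $\delta>0$. Let $\bF$ be a finite field and consider a linear code $\bF^d\to(\bF^s)^n$. Suppose that
each message coordinate can be recovered with probability greater than $1/|\bF|$ by reading two symbols
of a codeword in which up to $\delta n$ symbols are corrupted. Then
$\log(nd)=\Omega(\log^2 d/\log(2s))$.
\end{corollary}

A \emph{matching vector family} of size $d$ in $\bZ_6^r$ consists of vectors $u_1,\dots,u_d$ and
$v_1,\dots,v_d$ with $\langle u_i,v_j\rangle=0$ if and only if $i=j$. Grolmusz \cite{Gro00} constructed
families of size $2^{\Omega(\log^2r/\log\log r)}$. Bhowmick, Dvir, \& Lovett \cite{BDL14} proved the upper
bound $2^{O(r/\log r)}$ assuming the polynomial Freiman--Ruzsa conjecture, which is now a theorem
\cite{GGMT24}. We improve the exponent polynomially, without using that theorem.

\begin{corollary}\label{cor:mv}
Every matching vector family in $\bZ_6^r$ has size $2^{O(\sqrt{r\log r})}$.
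\end{corollary}

These results come from one statement about strings. Subgraphs of hypercubes on $n$ vertices have
degeneracy at most $\log n$ (see \cite{Gra70}), so each vertex can be given $\log n$ directions in such a
way that every edge has its direction at one of its ends. We show that a similar bound holds when each
vertex is replaced by a large set of strings of small rank.

\begin{theorem}\label{thm:main}
Let $(P_x)_{x\in V}$ be a finite family of finite subsets of $\bF^d$, each spanning a subspace of dimension
at most $s$, where $s\ge1$. Let $N\ge\max\{1,\,d\sum_x|P_x|\}$. For every integer $k\ge1$ there are sets
$C_x\subseteq[d]$ with
\[
  |C_x|\le 8\left(k\binom{s+k-1}{k}+\ln(4N)\right)(4N)^{1/k}
\]
such that, for all $x,y\in V$ and all distinct $a\in P_x$ and $b\in P_y$, the first coordinate where $a$
and $b$ differ belongs to $C_x\cup C_y$.
\end{theorem}

\noindent
For constant $s$, the choice $k=\lceil\log(4N)\rceil$ gives $|C_x|=O(\log^sN)$. The proof also yields a
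labeling scheme, in the usual unrestricted sense, for comparing linear combinations of long strings.

\begin{theorem}\label{thm:upper}
Fix $s$ and $c$. Suppose that each $x\in[n]$ holds a matrix $M_x\in\bZ^{d\times s}$, where $d$ and the
absolute values of the entries are at most $n^c$. There are labels of $O(\log^{2s+1}n)$ bits with the
following property. Given the labels of $x$ and $y$, and any $\alpha,\beta\in\bZ^s$ with entries of
absolute value at most $n^c$, a fixed decoder finds the position and value of the first nonzero entry of
$M_x\alpha-M_y\beta$, or reports that there is none.
\end{theorem}

The proof of Theorem~\ref{thm:main} measures a set of strings by the rank of its tensor powers, and it
borrows several ideas. Tensor powers are a standard way to amplify rank bounds (see \cite{Alo09}), and the
closure operation they define was studied by Nie \& Wang \cite{NW15}. Following this rank one coordinate
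at a time is close to the lexicographic description of standard monomials \cite{FRR06}. Our sampling
step is the argument of Karger, Klein, \& Tarjan \cite{KKT95}, and the use of $k$ rounds at rate
$N^{-1/k}$ resembles \cite{TZ05}.

Our lower bounds do not cover schemes in which the encoder and the decoder are both arbitrary. They
therefore do not give an explicit counterexample to the Implicit Graph Conjecture, or a superlogarithmic
bound for unrestricted PIR. We discuss this in Section~\ref{section:optimality}.

\section{Covering First Differences}\label{section:main}

\paragraph*{Notation.}
Logarithms are in base $2$, and $\unit_1,\dots,\unit_d$ is the standard basis of $\bF^d$. For
$0\le j\le d$, let $\pi_j:\bF^d\to\bF^d$ replace all coordinates after the $j$th by zero. We write
$a^{\otimes m}$ for the $m$th tensor power of $a$, with $a^{\otimes0}=1\in\bF$. The linear map
$\pi_j^{\otimes m}$ sends $a^{\otimes m}$ to $(\pi_ja)^{\otimes m}$. For a linear functional $f$ on
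$(\bF^d)^{\otimes m}$ we write $f[a]=f(a^{\otimes m})$; this is a homogeneous polynomial of degree $m$ in
$a$. Expanding $(\alpha_1u_1+\dots+\alpha_su_s)^{\otimes m}$ into monomials in $\alpha$ shows that
\begin{equation}\label{eq:local}
  \dim\spn\{a^{\otimes m}:a\in P_x\}\le\binom{s+m-1}{m}.
\end{equation}

A \emph{node} is a pair $(j,p)$ where $j\in[d]$ and $p=\pi_{j-1}a$ for some $a\in\bigcup_xP_x$. We say that
$a$ \emph{visits} this node. There are at most $N$ nodes. For a set $Q$ of nodes and $m\ge0$, define
\[
  U_j^m(Q)=\spn\{p^{\otimes m}:(j,p)\in Q\},\qquad \Phi_m(Q)=\sum_{j=1}^d\dim U_j^m(Q).
\]
Note that $\Phi_m(Q)\le|Q|$, and that $\Phi_0(Q)\ge1$ whenever $Q$ is nonempty.

\paragraph*{Strategy.}
We will assign to each node a value $\guess(j,p)\in\bF$, which predicts the next coordinate of the strings
visiting it. We want sets $C_x$ such that
\begin{equation}\label{eq:guess}
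  a_j=\guess(j,\pi_{j-1}a)\qquad\text{for all } a\in P_x \text{ and } j\notin C_x.
\end{equation}
This proves Theorem~\ref{thm:main}: two strings that first differ at $j$ visit the same node $(j,p)$, and
the guess there is wrong for at least one of them.

The guesses are assigned in rounds $m=k,\dots,1$, each using a random set of coordinates. The proof has
three phases:
\begin{enumerate}[itemsep=0pt]
\item In round $m$, we find guesses that are rational functions of degree at most $m$ in the prefix.
\item The potential $\Phi$ of the nodes without a guess drops in each round, so no node is left at the end.
\item Each $P_x$ needs only a few exceptional coordinates in each round.
\end{enumerate}

\subsection{Phase 1: One Round}

Fix $m\ge1$, a set $Q$ of nodes, and a set $T\subseteq[d]$. Let $P_x(j)$ be the set of $a\in P_x$ with
$(j,\pi_{j-1}a)\in Q$. For $0\le j\le d$, put
\[
  S_x(j)=\spn\{b^{\otimes m}: b\in P_x(i)\text{ for some }i\in T\text{ with }i>j\}.
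\]
We say that $j\in[d]$ is \emph{fresh for $x$} if some $a\in P_x(j)$ has $a^{\otimes m}\notin S_x(j)$.

\begin{lemma}\label{lemma:round}
There are subspaces $R_1,\dots,R_d$ of $(\bF^d)^{\otimes(m-1)}$ with the following properties.
\begin{enumerate}[label=(\arabic*),itemsep=0pt]
\item $\sum_{j=1}^d\dim R_j\le\sum_{i\in T}\dim U_i^m(Q)$.
\item For every $j$ and every linear functional $f$ on $(\bF^d)^{\otimes(m-1)}$ that vanishes on $R_j$, there
is a linear functional $g$ on $(\bF^d)^{\otimes m}$ such that
\[
  a_j\cdot f[\pi_{j-1}a]=g[\pi_{j-1}a]
\]
for all $x$ for which $j$ is not fresh and all $a\in P_x(j)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $W=\sum_{i\in T}U_i^m(Q)$ and $W_j=\pi_j^{\otimes m}(W)$, so that $W_0=0$ and $W_d=W$. The map
$\pi_{j-1}^{\otimes m}$ sends $W_j$ onto $W_{j-1}$. Let $K_j\subseteq W_j$ be its kernel. Then
\[
  \sum_{j=1}^d\dim K_j=\dim W\le\sum_{i\in T}\dim U_i^m(Q).
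\]
Let $\Lambda_j:(\bF^d)^{\otimes m}\to(\bF^d)^{\otimes(m-1)}$ be the linear map that takes coordinate $j$ of
the first factor and applies $\pi_{j-1}$ to each of the other factors. Define $R_j=\Lambda_j(K_j)$. This
gives (1).

For (2), the functional $f\circ\Lambda_j$ vanishes on $K_j$, so its restriction to $W_j$ factors through
$W_{j-1}$. Hence there is a linear functional $g$ such that
\begin{equation}\label{eq:factor}
  f(\Lambda_jw)=g(\pi_{j-1}^{\otimes m}w)\qquad\text{for all }w\in W_j.
\end{equation}
Suppose that $j$ is not fresh for $x$, and let $a\in P_x(j)$. Then $a^{\otimes m}$ is a linear combination
of tensors $b^{\otimes m}$, where $b\in P_x(i)$ for some $i\in T$ with $i>j$. For each such $b$ we have
$(\pi_{i-1}b)^{\otimes m}\in W$. Since $j\le i-1$, applying $\pi_j^{\otimes m}$ gives
$(\pi_jb)^{\otimes m}\in W_j$. By linearity, $w=(\pi_ja)^{\otimes m}$ also lies in $W_j$. Finally,
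\[
  \Lambda_jw=a_j\cdot(\pi_{j-1}a)^{\otimes(m-1)}
  \qquad\text{and}\qquad
  \pi_{j-1}^{\otimes m}w=(\pi_{j-1}a)^{\otimes m},
\]
so \eqref{eq:factor} is the required identity.
\end{proof}

\subsection{Phase 2: Every Node Gets a Guess}

Let $\rho=(4N)^{-1/k}$. Start with $C_x=\emptyset$ for all $x$, and let $Q_k$ be the set of all nodes. For
$m=k,k-1,\dots,1$, do the following.
\begin{enumerate}[itemsep=0pt]
\item Form $T_m\subseteq[d]$ by including each coordinate independently with probability $\rho$. Apply
Lemma~\ref{lemma:round} to $m$, $Q_m$ and $T_m$, obtaining subspaces $R_1^m,\dots,R_d^m$.
\item For each $x$, add to $C_x$ all coordinates that are fresh for $x$ in this round.
\item Let $Q_{m-1}=\{(j,p)\in Q_m:p^{\otimes(m-1)}\in R_j^m\}$.
\item For each $(j,p)\in Q_m\setminus Q_{m-1}$, choose a functional $f$ that vanishes on $R_j^m$ and has
$f[p]\ne0$. Take $g$ from Lemma~\ref{lemma:round}(2), and set $\guess(j,p)=g[p]/f[p]$.
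\end{enumerate}

\begin{lemma}\label{lemma:empty}
With probability at least $3/4$, we have $Q_0=\emptyset$ and \eqref{eq:guess} holds.
\end{lemma}
\begin{proof}
By construction, $U_j^{m-1}(Q_{m-1})\subseteq R_j^m$. Lemma~\ref{lemma:round}(1) therefore gives
\[
  \Phi_{m-1}(Q_{m-1})\le\sum_{i\in T_m}\dim U_i^m(Q_m).
\]
The set $T_m$ is independent of $Q_m$, so $\bE[\Phi_{m-1}(Q_{m-1})]\le\rho\cdot\bE[\Phi_m(Q_m)]$. It follows
that $\bE[\Phi_0(Q_0)]\le\rho^kN=1/4$, and so $Q_0$ is empty with probability at least $3/4$.

Suppose that $Q_0$ is empty, and let $a\in P_x$ and $j\notin C_x$. The node $(j,\pi_{j-1}a)$ belongs to
$Q_m\setminus Q_{m-1}$ for some $m$. In that round $a\in P_x(j)$ and $j$ is not fresh for $x$, so the guess
equals $a_j$ by Lemma~\ref{lemma:round}(2).
\end{proof}

\subsection{Phase 3: Few Fresh Coordinates}

Write $h=k\binom{s+k-1}{k}$ and $B=\lceil 8(h+\ln(4N))/\rho\rceil$.

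\begin{lemma}\label{lemma:fresh}
With probability at least $3/4$, we have $|C_x|\le B-1$ for all $x$.
\end{lemma}
\begin{proof}
Fix $x$. Reveal the coins that decide whether $j\in T_m$ round by round, and in the order $j=d,\dots,1$
within each round. Call the coin $(m,j)$ \emph{fresh} if $j$ is fresh for $x$ in round $m$. This depends
only on $Q_m$ and on $T_m\cap\{j+1,\dots,d\}$, so it is known before the coin is revealed.

If a fresh coin succeeds, meaning that $j\in T_m$, then $S_x(j-1)$ strictly contains $S_x(j)$. By
\eqref{eq:local}, this happens at most $\binom{s+m-1}{m}\le\binom{s+k-1}{k}$ times in round $m$. Thus at
most $h$ fresh coins succeed in total.

List the fresh coins in order, and continue the list with independent coins of bias $\rho$. The first $B$
coins of this list are independent and have bias $\rho$. If $|C_x|\ge B$, they are all fresh, so at most
$h\le\rho B/2$ of them succeed. By the Chernoff bound, this has probability at most
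$e^{-\rho B/8}\le1/(4N)$. At most $N$ of the sets $P_x$ are nonempty, and the others have $C_x=\emptyset$.
The union bound completes the proof.
\end{proof}

With probability at least $1/2$, the conclusions of Lemmas~\ref{lemma:empty} and~\ref{lemma:fresh} both
hold. This proves Theorem~\ref{thm:main}.

\section{Lower Bounds}

We first replace an algebraic scheme by a family of subspaces.

\begin{lemma}\label{lemma:linearize}
If $H$ has an algebraic color labeling scheme of size $s$, then there are a field $\bF'$ and subspaces
$L_x\subseteq(\bF')^d$ of dimension at most $s$ such that $\unit_j\in L_x+L_y$ for every edge $xy$ of
color $j$.
\end{lemma}
\begin{proof}
Let $e=xy$ have color $j$. In form (A), let $L_x$ be the row space of the matrix of $\ell_x$. Any $z$ with
$\ell_x(z)=\ell_y(z)=0$ has the same labels as the zero input, so $z_j=0$. Therefore $\unit_j\in L_x+L_y$.

In form (B), let $L_x$ be the column space of the $d\times s$ matrix $A_x$ whose $i$th row is
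$\ell_x(\unit_i)-\ell_x(0)$. The pair $(\ell_x(z),\ell_y(z))$ lies in the affine subspace $D_e^{-1}(0)$ for
$z=0$ and for $z=\unit_i$ with $i\ne j$, but not for $z=\unit_j$. So the $j$th row of $(A_x\ A_y)$ is not
in the span of the other rows. Hence $A_x\alpha+A_y\beta=\unit_j$ for some $\alpha,\beta\in\bF^s$.

In form (C), let $\bF'=\bF(z_1,\dots,z_d)$, and let $L_x$ be spanned by the gradients of the $s$ coordinates
of $\ell_x$. Differentiating \eqref{eq:scheme} by the chain rule gives $\unit_j\in L_x+L_y$.
\end{proof}

Given subspaces $(L_x)_{x\in V}$, call a family of sets $C_x\subseteq[d]$ a \emph{cover} if
$\unit_j\in L_x+L_y$ implies $j\in C_x\cup C_y$. Here we allow $x=y$.

\begin{proposition}\label{prop:cover}
Let $(L_x)_{x\in V}$ be $n$ subspaces of $\bF^d$ of dimension at most $s$, where $s\ge1$, and put
$\lambda=\log(8n^2d^2)$.
\begin{enumerate}[label=(\arabic*),itemsep=0pt]
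\item For every integer $k\ge1$ there is a cover in which every set satisfies
\[
  |C_x|\le8\left(k\binom{s+k-1}{k}+\lambda\right)2^{\lambda/k}\le8\big((2s)^k+\lambda\big)2^{\lambda/k}.
\]
\item Fix $\delta>0$. If every cover contains a set of size at least $\delta d$, then
$\lambda=\Omega(\log^2d/\log(2s))$. If in addition $s$ is constant, then $\lambda=\Omega(d^{1/s})$.
\end{enumerate}
\end{proposition}
\begin{proof}
For each triple $(x,y,j)$ with $\unit_j\in L_x+L_y$, choose $a\in L_x$ and $b\in L_y$ with $a-b=\unit_j$. Put
$a$ into $P_x$ and $b$ into $P_y$. These two strings first differ at $j$. There are at most $n^2d$ triples,
so (1) follows from Theorem~\ref{thm:main} with $N=2n^2d^2$.

For (2) we may assume that $d$ is large. The first claim is immediate if $\lambda\ge d^{1/4}$. It is also
immediate if $2s\ge d^{1/4}$, since $\lambda\ge\log d$. Otherwise let
\[
  k=\left\lfloor\frac{\log d}{4\log(2s)}\right\rfloor\ge\max\left\{1,\frac{\log d}{8\log(2s)}\right\}.
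\]
Then $(2s)^k\le d^{1/4}$, and (1) gives $\delta d\le16d^{1/4}2^{\lambda/k}$. For large $d$ this implies
$\lambda\ge\frac{k}{2}\log d$, as required. For constant $s$, take $k=\lceil\lambda\rceil$ in (1) to get
$\delta d=O(\lambda^s)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:labels}]
Take the subspaces of Lemma~\ref{lemma:linearize} and the cover of Proposition~\ref{prop:cover}(1), with
$k=\lceil12/\varepsilon\rceil\le13/\varepsilon$. Since $d\le n^2$, we have $2^\lambda\le8n^6$, and so
$2^{\lambda/k}\le2n^{\varepsilon/2}$. The coloring is proper, so each pair $(x,j)$ with $j\in C_x$ accounts
for at most one edge. Therefore
\[
  n^{1+\varepsilon}\le\sum_x|C_x|\le16\big((2s)^k+\lambda\big)n^{1+\varepsilon/2}.
\]
For large $n$ this gives $(2s)^k\ge n^{\varepsilon/3}$. Hence $2s\ge n^{\varepsilon^2/39}$, and
$s\ge n^{\varepsilon^2/40}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pir}]
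The two servers together have $n\le2^{q+2}$ possible queries, so $\lambda=O(q+\log d)$. If the client's
decoder depends on its private randomness, fix one valid decoder for each edge. Take the subspaces of
Lemma~\ref{lemma:linearize}, and let $\mu'$ and $\mu''$ be the two marginals shared by all the $\mu_j$. Every
cover satisfies
\begin{equation}\label{eq:pir}
  \sum_{j=1}^d\ \underset{(x,y)\sim\mu_j}{\bP}\left[\unit_j\in L_x+L_y\right]
  \le\sum_{j=1}^d\left(\underset{x\sim\mu'}{\bP}[j\in C_x]+\underset{y\sim\mu''}{\bP}[j\in C_y]\right)
  \le2\max_x|C_x|.
\end{equation}
The left side equals $d$. Proposition~\ref{prop:cover}(2) now gives the tradeoff, and also the bound for
constant $s$.

The communication is at least $\max\{q,s\}$ bits. Either $s\ge\log^2d$, or the tradeoff gives
$q=\Omega(\log^2d/\log\log d)$. If $q=O(\log d)$, the tradeoff gives $\log(2s)=\Omega(\log d)$.
\end{proof}

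To allow errors, suppose that the answers are linear over a finite field $\bF$, and that for every $z$ and
$j$ the client is correct with probability at least $1/|\bF|+\delta$. If $\unit_j\notin L_x+L_y$ and $z$ is
uniformly random, then $z_j$ is uniform and independent of the two answers. So each term on the left of
\eqref{eq:pir} is at least $\delta$, and the proof goes through for any fixed $\delta>0$.

\begin{proof}[Proof of Corollary~\ref{cor:ldc}]
Let $L_x$ be the row space of the map giving symbol $x\in[n]$, and take any cover. Suppose that
$X_j=\{x:j\in C_x\}$ has at most $\delta n$ elements. Encode a uniformly random $z$, and replace the symbols
in $X_j$ by zero. For all $x,y\notin X_j$, equal or not, we have $\unit_j\notin L_x+L_y$. So $z_j$ remains
uniform given any two symbols that the decoder reads, and the decoder succeeds with probability only
$1/|\bF|$, a contradiction. Thus $\sum_x|C_x|=\sum_j|X_j|\ge\delta nd$, and
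Proposition~\ref{prop:cover}(2) applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mv}]
We use a form of the reduction of Dvir \& Gopi \cite{DG16}. Let the family have size $d$. Define a
$d\times d$ matrix over $\bF_3$ by $A_{ij}=1-\langle u_i,v_j\rangle^2$. It has rank at most $r^2+1$, and
$A_{ij}\ne0$ exactly when $3$ divides $\langle u_i,v_j\rangle$. Let $\bar u_i,\bar v_j\in\bF_2^{r+1}$ be
obtained by reducing $u_i,v_j$ modulo $2$ and appending a $1$. Then $\langle\bar u_i,\bar v_j\rangle=1$
exactly when $2$ divides $\langle u_i,v_j\rangle$.

For $x\in\bF_2^{r+1}$, let $A^x$ be the matrix $A$ with row $i$ multiplied by $(-1)^{\langle\bar u_i,x\rangle}$,
and let $L_x$ be its column space. For $y=x+\bar v_j$, the entries $A^x_{ij}$ and $A^y_{ij}$ differ exactly
when $6$ divides $\langle u_i,v_j\rangle$, that is, when $i=j$. Hence $\unit_j\in L_x+L_y$. In any cover,
each $j$ therefore belongs to at least half of the sets $C_x$, so some $C_x$ has size at least $d/2$. The
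vectors $u_i$ are distinct, so $d\le6^r$ and $\lambda=O(r)$. Proposition~\ref{prop:cover}(2) gives
$\log^2d=O(r\log r)$.
\end{proof}

\section{Labeling Scheme}

We now store the guesses of Section~\ref{section:main} in the labels. This is cheap because each vertex
only needs their restriction to its own subspace, at its own exceptional coordinates.

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $N=dn(2n^c+1)^s$. Let $\bF$ be a prime field with more than $\max\{N,4sn^{2c}\}$ elements and with
$|\bF|=n^{O(1)}$. The entries of $M_x\alpha-M_y\beta$ have absolute value at most $2sn^{2c}$, so they are
determined by their images in $\bF$. Let $P_x\subseteq\bF^d$ consist of the vectors $M_x\alpha$, over all
allowed $\alpha$. Run the construction of Section~\ref{section:main} with $k=\lceil\log(4N)\rceil$, and fix
an outcome satisfying Lemmas~\ref{lemma:empty} and~\ref{lemma:fresh}. Then $|C_x|=O(\log^sn)$.

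We make the choices in step 4 uniformly across nodes. Fix $j$ and $m$. A uniformly random functional
vanishing on $R_j^m$ has $f[p]=0$ with probability $1/|\bF|<1/N$ at each given node
$(j,p)\in Q_m\setminus Q_{m-1}$. So a single functional $f_{j,m}$ serves all of these nodes. Let $g_{j,m}$ be
the corresponding functional from Lemma~\ref{lemma:round}(2). Since $f_{j,m}[p]=0$ for all
$(j,p)\in Q_{m-1}$, every node satisfies
\begin{equation}\label{eq:rational}
  \guess(j,p)=\frac{g_{j,m}[p]}{f_{j,m}[p]},\qquad\text{where $m\in[k]$ is largest with } f_{j,m}[p]\ne0.
\end{equation}

The label of $x$ contains $|\bF|$, $k$, and the following for each $j\in C_x$:
\begin{enumerate}[itemsep=0pt]
\item The index $j$ and row $j$ of $M_x$.
\item For each $m\in[k]$, the coefficients of $f_{j,m}[\pi_{j-1}M_x\alpha]$ and
$g_{j,m}[\pi_{j-1}M_x\alpha]$, as polynomials in $\alpha$.
\end{enumerate}
Each polynomial is homogeneous of degree at most $k$ in $s$ variables, so it has $O(k^{s-1})$ coefficients.
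The label therefore has $O(\log^sn\cdot k\cdot k^{s-1}\cdot\log n)=O(\log^{2s+1}n)$ bits.

For $a\in\bigcup_xP_x$, define the string $\res(a)$ by $\res(a)_j=a_j-\guess(j,\pi_{j-1}a)$. From the label of
$x$ and the vector $\alpha$, the decoder can compute $\res(M_x\alpha)$: it is zero outside $C_x$ by
\eqref{eq:guess}, and its other entries are obtained from \eqref{eq:rational}. If $a$ and $b$ agree before
coordinate $j$, then $\res(a)_j-\res(b)_j=a_j-b_j$. So $\res(M_x\alpha)-\res(M_y\beta)$ is zero if
$M_x\alpha=M_y\beta$, and otherwise its first nonzero entry has the position and value that we want.
\end{proof}

For example, consider the bipartite graph recording which of $n$ points lie above which of $n$ lines.
Suppose that the slopes are integers of absolute value at most $n^c$. Suppose also that the intercepts and
the coordinates of the points have the form $\sum_{j=1}^{d}w_jt^{-j}$, where $d\le n^c$, the $w_j$ are
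integers with $|w_j|\le n^c$, and $t\ge5n^{2c}$ is a common base. Adjacency is the sign of a linear
combination of these numbers, and this is the sign of its first nonzero digit. Theorem~\ref{thm:upper} with
$s=2$ gives adjacency labels of $O(\log^5n)$ bits, although the coordinates may have polynomially many bits.

\section{Optimality}\label{section:optimality}

If a set $S$ of vertices spans edges of $t$ distinct colors, then its labels determine $t$ coordinates of
$z$. Over $\bF_2$ this gives $s\ge t/|S|$, which is the counting bound for our problem.
Theorem~\ref{thm:labels} cannot be proved in this way.

\begin{proposition}\label{prop:counting}
For all large $d$ there is a properly edge-colored $d$-regular multigraph with $d$ colors and $n=2d^4$
vertices in which every set $S$ of vertices spans at most $3|S|$ colors.
\end{proposition}
\begin{proof}
Take $d$ independent uniformly random perfect matchings, one for each color. Sets with more than $d$
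vertices satisfy the claim trivially. If $|S|=r\le d$, then $S$ spans at least $3r$ edges with probability
at most $\binom{dr^2/2}{3r}(2/n)^{3r}\le(d^2/n)^{3r}$. There are at most $n^r$ such sets, and
$\sum_{r\ge1}(d^6/n^2)^r<1$.
\end{proof}

The case $s=1$ of Theorem~\ref{thm:main} is optimal up to a constant factor. Indeed, if $P_x=\{x\}$ for
$x\in\zo^d$, then the sets $C_x$ must cover all $d2^{d-1}$ edges of the hypercube, so one of them has size
at least $d/2=\Omega(\log N)$. In the same way, the parity labels of the introduction show that the bound
$q=\Omega(d^{1/s})$ is optimal for $s=1$. For queries of $O(\log d)$ bits, there are linear schemes with
answers of size $d^{1/2+\varepsilon}$ \cite{BIK05}, so only the exponent of $d$ remains to be determined in
that range. For total communication, a large gap remains between $\log^2d/\log\log d$ and the upper bound
of \cite{DG16}.

The main open problem is to remove the assumption that the scheme is algebraic. We need the form of the
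scheme in order to obtain \eqref{eq:local}, which says that a few edges at a vertex account for all the
others, even after taking tensor powers. We know of no substitute for arbitrary labels. Requiring the
decoder to depend only on the XOR of the two labels is not enough, since by \cite{EHZ23} every adjacency
labeling scheme can be put in that form at a constant-factor cost. A version of Theorem~\ref{thm:main} for
arbitrary labels would give a superlogarithmic lower bound for all two-server PIR schemes.

\end{document}
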